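\documentclass[reqno,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}
\def\p{\partial}
\def\gs{\mbox{$g \mkern -8mu /$}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\hori}{\mathcal{H}^+}
\newcommand{\scri}{\mathcal{I}^+}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ga}{g_{\mathrm{app}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Polynomial scattering data on Schwarzschild]{Scattering from polynomially decaying data for the Einstein vacuum equations on the Schwarzschild background}
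\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the scattering problem for the Einstein vacuum equations, without symmetry, for radiation fields on future null infinity that decay only at a sufficiently fast inverse polynomial rate. The data are of Gevrey class and of arbitrary size, and no radiation crosses the event horizon. We construct a vacuum spacetime that attains the data at late retarded times and settles down to Schwarzschild. Its metric extends continuously to the event horizon. For generic data, near every point of the horizon the Christoffel symbols fail to be square integrable and the curvature is unbounded. In this setting this proves a conjecture of Dafermos, Holzegel and Rodnianski, whose construction requires fast exponential decay.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the Einstein vacuum equation
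\begin{equation}\label{EVE}
\Ric(g)=0
\end{equation}
for a four-dimensional spacetime that settles down to a Schwarzschild black hole. We treat it as a scattering problem. The gravitational radiation is prescribed on future null infinity $\scri$, none is allowed to cross the future event horizon $\hori$, and the spacetime is to be built from these data.

For linear fields on black hole backgrounds, scattering is well understood. We refer to \cite{Dimock, Nicolas, DRS} for the wave equation and to \cite{Masaood} for linearized gravity. For semilinear waves with the null condition on Schwarzschild, Huo and Wang \cite{HW} solved the scattering problem with the short pulse data of Christodoulou \cite{Chr}, following work of Wang and Yu \cite{WY} in Minkowski space. Their data are large and compactly supported on $\scri$, and trivial on $\hori$. Their equation is a model for \eqref{EVE}.

For \eqref{EVE} itself, the closest result is due to Dafermos, Holzegel and Rodnianski \cite{DHR}. They constructed vacuum black holes from data on $\hori\cup\scri$ that approach Kerr at a sufficiently fast \emph{exponential} rate. This rate offsets the red-shift of the horizon, which amplifies waves when one solves backwards. However, the radiation emitted by a generic black hole is expected to have a polynomial tail. It was conjectured in \cite{DHR}, see also \cite{ICM}, that data with a suitably fast inverse polynomial decay still give rise to a vacuum spacetime, regular away from $\hori$, and that generically its Christoffel symbols are not locally square integrable at $\hori$. The event horizon would then be a weak null singularity, of the kind studied in \cite{Luk, DL} in connection with black hole interiors.

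The singular behaviour was confirmed for the linear wave equation by Dafermos and Shlapentokh-Rothman \cite{DS}. In the nonlinear theory, the Robinson--Trautman horizons are known to have only finite differentiability \cite{CS}, but their curvature is bounded. The stability theorems \cite{DHRT, KS, Hintz, Szeftel} start from regular Cauchy data and do not prescribe the radiation. The scattering theory of \cite{KK} concerns a neighbourhood of spacelike infinity. To our knowledge, neither half of the conjecture was known for \eqref{EVE}.

We prove both halves when the final state is Schwarzschild, the horizon data are trivial, and the data on $\scri$ are of Gevrey class.

\subsection{Main results}
We normalize the final mass to $1$. In outgoing Eddington--Finkelstein coordinates, the Schwarzschild metric is
\[
g_0=-\eta\,du^2-2\,du\,dr+r^2\sigma,\qquad \eta=1-\frac2r,
\]
where $\sigma$ is the round metric on $S^2$, whose points we denote by $\omega$. Null infinity is $\{r=\infty\}$. The future event horizon is approached as $u\to\infty$, $r\to2$, and its surface gravity is $\kappa=\frac14$. The region $r<2$ of these coordinates is the white hole. We work in
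\[
\M=\{r\ge\tfrac32,\ u-r^{-1}\ge u_0\},
\]
which has a spacelike past boundary. Sizes of tensors refer to their components in the Cartesian coordinates $x^0=u+r$, $x^i=r\omega^i$, and $\p$ stands for derivatives in these coordinates. Let $\Omega_1,\Omega_2,\Omega_3$ be the rotation fields, and let $\Omega^\gamma$ be the collection of all their products of length $\gamma$.

The scattering datum is the Bondi shear, a symmetric trace-free tensor $\Theta_{AB}(u,\omega)$ on $S^2$.

\begin{definition}
For $s>1$ and $N>0$, let $\G_{s,N}$ be the Banach space of shears on $\{u\ge1\}$ with
\[
\|\Theta\|_{\G}=\sup_{\beta,\gamma\ge0}\ \sup_{u\ge1}\ \frac{u^N\|\p_u^\beta\Omega^\gamma\Theta(u)\|_{H^2(S^2)}}{((\beta+\gamma)!)^s}<\infty .
\]
\end{definition}
This space contains $u^{-N}$ times any trace-free tensor harmonic. It also contains all compactly supported shears of Gevrey order less than $s$.

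\begin{theorem}[Scattering Theorem]\label{thm1}
Fix $s>1$ and an integer $m\ge12$. There are $c_*$ and $N_0$, depending only on $s$ and $m$, with the following property. For every $N\ge N_0$ and every $\Theta\in\G_{s,N}$, there are $u_0$ and a $C^m$ solution $g$ of \eqref{EVE} on $\M$ such that:
\begin{enumerate}
\item $|\p^\alpha(g-g_0)|\lesssim r^{-1}u^{-N+c_*}$ for $|\alpha|\le m$.
\item Up to $O(r^{-m})$, the metric agrees with the Bondi--Sachs expansion with shear $\Theta$ and final mass $1$. In particular,
\[
\lim_{r\to\infty}r^{-1}(g_{AB}-r^2\sigma_{AB})=\Theta_{AB}.
\]
Every point of $\M$ is joined to $\scri$ by a future timelike curve.
\item For large $u$, a neighbourhood of $\{r=2\}$ carries Kruskal-type coordinates $(U,V,\omega)$, with $U<0$, in which $g$ extends continuously to the null hypersurface $\hori=\{U=0\}$. On $\hori$, the metric and its first tangential derivatives are those of Schwarzschild.
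\end{enumerate}
\end{theorem}

No smallness is assumed. As in \cite{DHR}, the size of the data affects the time $u_0$ from which the solution is obtained.

\begin{theorem}[Singular event horizon]\label{thm2}
There is a dense $G_\delta$ subset of $\G_{s,N}$ on which the solution of Theorem \ref{thm1} has the following properties.
\begin{enumerate}
\item In the coordinates $(U,V,\omega)$, the Christoffel symbols are not square integrable, and the curvature is not bounded, in any neighbourhood of any point of $\hori$.
\item The generators of $\{V=0\}$ are null geodesics that reach $\hori$ in finite affine time. The tidal curvature is unbounded on every nonempty open set of them.
\end{enumerate}
\end{theorem}
The second statement shows that the blow-up is not an effect of the coordinates.

\begin{remark}
The conjecture of \cite{DHR} also allows Kerr final states, nontrivial data on $\hori$, and data of finite regularity. These cases are not treated here. As in \cite{DHR, HW}, we do not claim uniqueness among all solutions with the given data. We also do not prove that every other continuous extension has Christoffel symbols outside $L^2_{\mathrm{loc}}$.
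\end{remark}

\subsection{Outline of the proof}
Two kinds of estimates are available when \eqref{EVE} is solved backwards. The energy estimate in wave gauge loses no derivatives and holds near any approximate solution, but it allows exponential growth in time. The Regge--Wheeler and Zerilli equations give polynomial bounds, but they lose derivatives and apply only on exact Schwarzschild. Neither kind closes by itself for polynomially decaying data. We use one after the other.

First we expand the metric in powers of the data, $g\sim g_0+\sum h_n$. Each term solves the linearized equation on Schwarzschild with a source. We construct a solution operator that loses a fixed number of derivatives and of powers of $u$, and exactly one power of $r$. For Gevrey data this gives
\[
|h_n|\le (An^\nu u^{-\theta})^n,\qquad \theta=N-c_*,
\]
where $\nu$ \emph{does not depend on $N$}. The series may diverge. But if $\theta\ge\nu+1$, then keeping the terms with $n\le u$ leaves an error of size $(2A/u)^{u-1}$, which decays faster than every exponential. The wave gauge estimate removes such an error, and it needs no information about trapping or null structure. Truncating a divergent series at an optimal order is classical in averaging theory \cite{Nei}. Correcting a very accurate approximate solution by a crude energy estimate is in the spirit of \cite{Gre}.

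All of this takes place in the coordinates $(u,r)$, in which the solution is regular across $r=2$. The singularity appears only on passing to $U=-e^{-\kappa u}$, because polynomial decay in $u$ is logarithmic in $U$. To prove that it occurs, we find a gauge invariant part of the shear near $r=2$ that is governed by $h_1$. We bound it from below by a time translation argument, an idea taken from \cite{DS}.

Section \ref{sec2} sets up the norms, the energy estimate and the expansion at null infinity. Section \ref{sec3} treats the linearized equations. Section \ref{sec4} constructs the spacetime, and Section \ref{sec5} studies its event horizon.

\section{Preliminaries}\label{sec2}
\subsection{Notations}
We write $D$ and $\Delta$ for the connection and the Laplacian of $\sigma$, and $\mathrm{TF}$ for a trace-free part. On spherical harmonics of degree $\ell$, we set
\[
\lambda=\ell(\ell+1),\qquad \mu=\lambda-2,\qquad \Lambda=\mu+\frac6r .
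\]
We fix a smooth function $\chi$ that vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. The components of $g_0$ and $g_0^{-1}$ are polynomials in $r^{-1}$ and $\omega$. Moreover $\det g_0=-1$ and $\p g_0=O(r^{-2})$.

Let $\A^{j,p}$ be the space of smooth functions on $\{u\ge1,\ r\ge\frac32\}$ all of whose derivatives $\p_r^\alpha\p_u^\beta\Omega^\gamma$ are $O(r^{-j}u^{-p})$. For a large parameter $\B$, define
\begin{equation}\label{norm}
\|a\|_{j,p;k}=\sum_{2\alpha+\beta+\gamma\le k}\frac{\B^{-5\alpha-\beta-\gamma}}{\alpha!\,\beta!\,\gamma!}\ \sup_{u,r}\ r^ju^p\|\p_r^\alpha\p_u^\beta\Omega^\gamma a\|_{H^2(S^2)} .
\end{equation}
Here $\|a\|_{H^2}=\|(1-\Delta)a\|_{L^2}$, and we take the $\ell^2$ sum over the collection $\Omega^\gamma$. Thus $\|\Omega^\gamma a\|_{H^2}=\|(-\Delta)^{\gamma/2}a\|_{H^2}$. Since $H^2(S^2)$ is an algebra, the Leibniz rule gives
\begin{equation}\label{alg}
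\|aa'\|_{j+j',p+p';k}\le C\|a\|_{j,p;k}\|a'\|_{j',p';k}
\end{equation}
with an absolute constant. Shifting an index in \eqref{norm} shows that, for $k\le\B$, the operators $\p_u$ and $\Omega_i$ cost one level of $k$ and a factor $\B^2$, while $\p_r$ costs two levels and a factor $\B^6$. In particular,
\begin{equation}\label{der}
\|\p a\|_{j,p;k}\le C\B^6\|a\|_{j,p;k+2}\qquad(k+2\le\B).
\end{equation}
Since $q!\le k^q$ for $q\le k$, we also have
\begin{equation}\label{gev}
\|\Theta\|_{0,N;k}\le e^2\|\Theta\|_{\G}\qquad\text{if }\B\ge k^s .
\end{equation}

\begin{definition}
A linear operator $T$ is \emph{tame from $j$ to $j'$} if there is an integer $c\ge2$ such that
\[
\|Ta\|_{j',p-c;k}\le\B^c\|a\|_{j,p;k+c}
\]
for all $p\ge2c$, all $k$, all $\B\ge k+c$ and all $a\in\A^{j,p}$ in its domain.
\end{definition}
It is essential that $c$ is independent of $p$, $k$ and $\B$. Enlarging $c$ absorbs multiplicative constants and any fixed lower bound on $\B$. Sums and compositions of tame operators are tame. Directly from \eqref{norm}, the following operators are tame:
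\begin{itemize}
\item $\p_u$, $\p_r$, $\Omega_i$, $\int_u^\infty$, and multiplication by a polynomial in $\omega$, from $j$ to $j$;
\item $\int_r^\infty$, from $j+1$ to $j$ when $j>0$;
\item multiplication of the $\ell$-th mode by $\mathfrak m_\ell(r)$, from $j$ to $j-i$, provided that $|\p_r^\alpha\mathfrak m_\ell|\le C^{\alpha+1}\alpha!\,(1+\lambda)^Cr^i$.
\end{itemize}
The last class contains the powers of $r$, and also $\Lambda^{\pm1}$ for $\ell\ge1$. This follows from Cauchy's estimate on the disc of radius $r/2$ about $r$.

\subsection{Energy estimates scheme}
Assume $u_0\ge1$ and let
\[
\tau=u+\log r,\qquad \M_{\tau_1}=\M\cap\{\tau\ge\tau_1\},\qquad
\|\phi\|_L^2=\int_{\M_{\tau_1}}e^{2L\tau}r^{-1}|\phi|^2\,d^4x .
\]
The sets $\M\cap\{\tau\le T\}$ are compact.

\begin{lemma}\label{energy}
There are absolute constants $\varepsilon_0,L_0,C$ with the following property. Suppose that
\begin{equation}\label{close}
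r|g-g_0|+r|\p(g-g_0)|+r^2|g^{uu}|\le\varepsilon_0\quad\text{on }\M_{\tau_1}.
\end{equation}
Then $\M_{\tau_1}$ has a spacelike past boundary. For $L\ge L_0$ and every $\phi\in C^2$ that vanishes for large $\tau$,
\begin{equation}\label{crude}
L\big(\|\phi\|_L+\|\p\phi\|_L\big)\le C\|r\,g^{\alpha\beta}\p_\alpha\p_\beta\phi\|_L .
\end{equation}
\end{lemma}
\begin{proof}
We have $g_0^{uu}=0$, $g_0^{ur}=-1$ and $g_0^{rr}=\eta$. For small $\varepsilon_0$ it follows that
\[
g^{-1}(d\tau,d\tau)\le-r^{-1},\qquad g^{-1}\big(d(u-r^{-1}),d(u-r^{-1})\big)\le-r^{-2},\qquad g^{rr}|_{r=3/2}<0 .
\]
The field $X=\p_u+\frac2r\p_r$ is uniformly timelike, and $\tau$, $u-r^{-1}$ and $r$ increase along it. This proves the first claim.

Let $\mathbb T$ be the energy-momentum tensor of $\phi$. In an orthonormal frame with $e_0$ parallel to $X$, a future timelike vector $n$ satisfies $\mathbb T(e_0,n)\gtrsim(n^0-|\vec n|)|\p\phi|^2$. Hence
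\[
\mathbb T(X,-\operatorname{grad}\tau)\gtrsim r^{-1}|\p\phi|^2 .
\]
The Christoffel symbols of $g$ and the deformation tensor of $X$ are $O(r^{-1})$. Integrate the divergence of $e^{2L\tau}\mathbb T(X,\cdot)$ and drop the boundary terms, which have a good sign. We find
\[
L\|\p\phi\|_L^2\lesssim\|\p\phi\|_L^2+\|\p\phi\|_L\|r\,g^{\alpha\beta}\p_\alpha\p_\beta\phi\|_L .
\]
Integration by parts in $u$ gives $L\|\phi\|_L\le\|\p_u\phi\|_L$. Now take $L$ large.
\end{proof}

\subsection{The expansion at null infinity}\label{secBondi}
We use the classical formal solution of Bondi, van der Burg and Metzner \cite{BBM} and Sachs \cite{Sachs}; see also \cite{BT, MW}. It may be stated as follows. Consider formal power series in $r^{-1}$ of the form $g_0+O(r^{-1})$ in the Bondi gauge
\[
g_{rr}=g_{rA}=0,\qquad\det g_{AB}=r^4\det\sigma,
\]
with
\[
g_{AB}=r^2\sigma_{AB}+r\Theta_{AB}+\tfrac14|\Theta|^2\sigma_{AB}+\sum_{i\ge1}r^{-i}E^{(i)}_{AB}.
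\]
For these series, \eqref{EVE} reduces to a triangular system. The unknowns are, in order, the mass aspect, the angular momentum aspect, and the trace-free parts of $E^{(1)},E^{(2)},\dots$. The $u$-derivative of each unknown is a differential polynomial in $\Theta$ and the preceding unknowns. All other coefficients are differential polynomials in these quantities.

We integrate this system from $u=\infty$, where the mass aspect is set to $1$ and the other unknowns to $0$. For $\Theta=0$ the result is $g_0$. Fix an integer $J$, and let $g_0+b$ be the series with its Cartesian components truncated after order $r^{-J}$. The construction involves finitely many differentiations, products and integrations, and it makes sense once $N$ is large in terms of $J$. We write $b=\sum_nb_n$, a finite sum in which $b_n$ is homogeneous of degree $n$ in $\Theta$. Note that $b(\p_r,\p_r)=0$.

Let $G(g)$ be the Einstein tensor. It is convenient to use
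\[
\mathcal E(g)=(-\det g)^3G(g),
\]
which is a polynomial in $g,\p g,\p^2g$. Then $\mathcal E(g_0+\sum\epsilon^nb_n)=\sum_{n\ge1}\epsilon^ne_n$ is a polynomial in $\epsilon$ and $r^{-1}$. It is divisible by $r^{-J-1}$, because the omitted terms of the series are $O(r^{-J-1})$. By \eqref{alg} and the list of tame operators, there is $c=c(J)$ such that
\begin{equation}\label{bondi}
\|b_n\|_{1,nN-c;k}+\|e_n\|_{J+1,nN-c;k}\le\B^c\|\Theta\|^n_{0,N;k+c}\qquad(N\ge2c,\ \B\ge k+c).
\end{equation}
The number of nonzero $b_n$ and $e_n$ depends only on $J$.

\section{The linearized equations}\label{sec3}
Let $G'$ be the linearization of $G$ at $g_0$. It is also the linearization of $\mathcal E$. The goal of this section is the following statement.

\begin{proposition}\label{solver}
For every sufficiently large integer $J$ there is an operator $\mathbf S$, tame from $J+1$ to $J$, such that $G'\mathbf Sf=f$ for every divergence-free symmetric tensor $f\in\A^{J+1,p}$ with $p$ large. It commutes with rotations and with translations in $u$. The value of $\mathbf Sf$ at time $u$ depends only on the values of $f$ at times $u'\ge u$.
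\end{proposition}
The last two properties will hold for each operator used in the construction.

\subsection{The master equations}
Let $\hat g=-\eta\,du^2-2\,du\,dr$, whose wave operator is $\hat\Box=-2\p_u\p_r+\p_r\eta\p_r$. We consider
\begin{equation}\label{master}
\hat\Box\Psi-\V\Psi=F,
\end{equation}
where $\V$ acts on the $\ell$-th mode as one of the potentials
\begin{gather*}
\V_0=\frac\lambda{r^2}+\frac2{r^3}\quad(\ell\ge0),\qquad\V_-=\frac\lambda{r^2}-\frac6{r^3}\quad(\ell\ge2),\\
\V_+=\frac1{\Lambda^2}\Big(\frac{\mu^2\lambda}{r^2}+\frac{6\mu^2}{r^3}+\frac{36\mu}{r^4}+\frac{72}{r^5}\Big)\quad(\ell\ge1).
\end{gather*}
The last two are the potentials of Regge--Wheeler \cite{RW} and Zerilli \cite{Zer}. For $\ell=1$ we have $\V_+=2r^{-3}$. On $r\ge\frac32$, and uniformly in $\ell$,
\begin{equation}\label{pot}
\V\gtrsim r^{-3},\qquad|\V'|\lesssim\V,\qquad|\p_r^\alpha\V|\le C^{\alpha+1}\alpha!\,(1+\lambda)r^{-2}.
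\end{equation}

\begin{lemma}\label{scalar}
For $j\ge2$, equation \eqref{master} has a solution operator that is tame from $j+1$ to $j$. Solutions in $\A^{1,2}$ are unique.
\end{lemma}
\begin{proof}
We prove a priori estimates for a solution $\Psi\in\A^{1,2}$. Integration over $S^2$ is understood, so that $|\cdot|$ is the $L^2(S^2)$ norm. In Steps 1--3, suppose that $F$ and a fixed number of its derivatives by $\p_u$ and $\Omega$ are bounded by $r^{-j-1}u^{-p}$. All constants are independent of $p$, for $p$ large in terms of $j$.

\emph{Step 1: the degenerate energy.} Let $E(u)=\int_2^\infty(\eta\Psi_r^2+\V\Psi^2)\,dr$. Multiplying \eqref{master} by $\Psi_u$ gives
\[
F\Psi_u=\p_r(\eta\Psi_r\Psi_u-\Psi_u^2)-\tfrac12\p_u(\eta\Psi_r^2+\V\Psi^2).
\]
Integrate over $r\ge2$, $u'\ge u$. The term at $r=2$ is nonnegative, so
\[
\tfrac12E(u)\le-\int_2^\infty F\Psi(u,r)\,dr-\int_u^\infty\!\!\int_2^\infty F_u\Psi\,dr\,du'.
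\]
Since $\V\gtrsim r^{-3}$, the right side is at most $Cu^{1-p}\sup_{u'\ge u}E(u')^{1/2}$. Therefore $E(u)\lesssim u^{2-2p}$.

\emph{Step 2: the red-shift.} We use the idea of \cite{DR}. For a function $q(r)$,
\[
qF\Psi_r=-\p_u(q\Psi_r^2)+\tfrac12\p_r(q\eta\Psi_r^2-q\V\Psi^2)+\tfrac12(q\eta'-q'\eta)\Psi_r^2+\tfrac12(q\V)'\Psi^2 .
\]
Take $q\ge0$ equal to $e^{ar}$ on $[\frac32,3]$ and to $0$ on $[4,\infty)$. By \eqref{pot}, we can fix $a>0$ so that $(q\V)'\ge0$ on $[\frac32,2]$. On this interval $-q'\eta\ge0$ as well.

Integrate over $r\ge\frac32$, $u'\ge u$. The term at $r=\frac32$ is nonnegative. The negative bulk terms lie in $r\ge2$ and are controlled by $E$. The source is absorbed using $q\eta'\Psi_r^2$. Thus $\int_{3/2}^3\Psi_r^2\,dr\lesssim u^{3-2p}$. Together with Step 1, this gives
\begin{equation}\label{first}
|\Psi|\lesssim r^{1/2}u^{2-p}.
\end{equation}
Taking $F=0$ in these two steps proves uniqueness.

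\emph{Step 3: decay in $r$.} Let $r(u')$, $u'\ge u$, solve $dr/du'=-\eta/2$ with $r(u)=r$. This curve moves monotonically towards $r=2$, and $r\le u'\,r(u')$. Equation \eqref{master} is a transport equation for $\Psi_r$ along it, so
\begin{equation}\label{transport}
\Psi_r(u,r)=\frac12\int_u^\infty e^{-\frac12\int_u^{u'}\eta'}\,(\V\Psi+F)(u',r(u'))\,du' .
\end{equation}
Suppose that $|\V\Psi+F|\lesssim r^{-i}u^{-p'}$, with $1<i\le j+1$ and $p'\ge i+2$. Since $\eta'>0$, we obtain $|\Psi_r|\lesssim r^{-i}u^{i+1-p'}$. Integration from $r=\infty$ then gives $|\Psi|\lesssim r^{1-i}u^{i+1-p'}$.

By \eqref{first} applied to $(1-\Delta)\Psi$, we can start with $i=\frac32$. Each repetition uses two more angular derivatives and raises $i$ by one, until $i=j+1$. Hence
\[
|\Psi|+|\Psi_r|\lesssim r^{-j}u^{c_1-p},\qquad c_1=c_1(j).
\]
The equation commutes with $\p_u$ and $\Delta$. So the terms with $\alpha\le1$ in $\|\Psi\|_{j,p-c_1;k}$ are bounded by $\B^c\|F\|_{j+1,p;k+c}$, for some $c=c(j)$.

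\emph{Step 4: higher derivatives in $r$.} Write $\Psi^{(\alpha)}=\p_r^\alpha\Psi$, and let $\alpha\ge1$. On $[\frac32,3]$ we use
\[
\big(-2\p_u+\eta\p_r+(\alpha+1)\eta'\big)\Psi^{(\alpha+1)}=\p_r^\alpha(\V\Psi+F)-\sum_{i\ge2}\tbinom{\alpha+1}{i}\eta^{(i)}\Psi^{(\alpha+2-i)} .
\]
The curves of Step 3 stay in this interval, where $\eta'\ge\frac29$. Integration as in \eqref{transport} therefore loses no power of $u$. On $[3,\infty)$ we use instead
\[
\eta\Psi^{(\alpha+1)}=2\p_u\Psi^{(\alpha)}+\p_r^{\alpha-1}(\V\Psi+F)-\sum_{i\ge1}\tbinom{\alpha}{i}\eta^{(i)}\Psi^{(\alpha+1-i)} .
\]
Let $X_\alpha$ and $Y_\alpha$ be the sums of the terms with exactly $\alpha$ derivatives in $r$ in $\|\Psi\|_{j,p-c_1;k}$ and $\|F\|_{j,p-c_1;k}$, respectively.

Both right sides contain at most $\alpha$ derivatives of $\Psi$ in $r$. They also contain one extra $\p_u$ or at most two extra angular derivatives. This is allowed by the grading in \eqref{norm}, and it costs at most $\B^4$. Placing $i$ derivatives on a coefficient costs at most $(C\B)^i$, by \eqref{pot}. Since each $\p_r$ carries the weight $\B^{-5}$,
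\[
X_{\alpha+1}\le C\B^{-1}\sum_{i=0}^\alpha(C\B^{-4})^i(X_{\alpha-i}+Y_{\alpha-i}).
\]
Sum over $\alpha$ and take $\B$ large. This gives $\sum X_\alpha\le2(X_0+X_1)+\sum Y_\alpha$, which is the tame estimate.

\emph{Step 5: existence.} If $F$ has compact support and finitely many modes, the advanced solution of \eqref{master} vanishes for large $\tau$, and the estimates apply to it. For general $F$, truncate in $u$, $r$ and $\ell$. The corresponding solutions are bounded in every seminorm of $\A^{j,p-c}$, so a subsequence converges to a solution in that space. The a priori estimate applies to the limit.
\end{proof}

Since $r\Box_{g_0}\phi=(\hat\Box-\V_0)(r\phi)$, the lemma also gives:
\begin{equation}\label{box}
\Box_{g_0}^{-1}\text{ is tame from $j+1$ to $j$ for }j\ge3,\quad\text{with uniqueness in }\A^{2,2}.
\end{equation}

\subsection{Reconstruction of the metric}\label{secRec}
We first solve $G'h=f$ by an operator that is tame from $J+1$ to $J-c_0$, where $c_0$ is an absolute constant.

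In this subsection, $a,b,c,d$ are indices in the $(u,r)$-plane. We write $\nabla$ and $\epsilon_{ab}$ for the connection and area form of $\hat g$, and $r_a=\nabla_ar$. Then $r^ar_a=\eta$ and $\nabla_ar_b=r^{-2}\hat g_{ab}$. We decompose $f$ into spherical harmonics and parities. Passing between Cartesian components and the scalar potentials below involves only angular derivatives, inverses of $\Delta$ and $\Delta+2$ on their ranges, polynomials in $\omega$ and fixed powers of $r$. These operations are tame.

The expressions for $G'$ used below are the standard ones \cite{GS, MP}. The one-form $Z$ is that of \cite{ST}. We give the reconstruction with sources in full. Note that the residual $E=G'h-f$ is always divergence-free.

\subsubsection{Odd parity}
Let $Y$ be a harmonic of degree $\ell\ge1$, and let $Y^*_A$ be its rotated gradient. Write $f_{aA}=\frac12P_aY^*_A$, and look for $h$ whose only components are $h_{aA}=h_aY^*_A$. The $aA$ components of $G'h=f$ read
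\begin{equation}\label{odd}
\mu h_a=\epsilon_{ab}\nabla^b\zeta+r^2P_a,\qquad\text{where }\ \zeta=r^4\epsilon^{ab}\nabla_a(r^{-2}h_b).
\end{equation}
For $\ell\ge2$, we solve
\[
\nabla^a(r^{-2}\nabla_a\zeta)-\mu r^{-4}\zeta=-\epsilon^{ab}\nabla_aP_b .
\]
This is \eqref{master} with $\V_-$ for $\Psi=\zeta/r$. Define $h_a$ by the first equation in \eqref{odd}. The second then holds. The residual $E$ is a trace-free and divergence-free tensor on each sphere, so it vanishes.

For $\ell=1$ we have $\mu=0$, and $\dv f=0$ says that $r^2\epsilon_{ab}P^b$ is closed. Integrating it from $r=\infty$ gives $\zeta$ satisfying the first equation in \eqref{odd}. We set $h_r=0$ and obtain $h_u$ from the second equation, by another integration from $r=\infty$.

\subsubsection{Even parity, $\ell\ge1$}
Write
\[
f_{ab}=Q_{ab}Y,\qquad f_{aA}=\tfrac12Q_aD_AY,\qquad f_{AB}=\tfrac12r^2Q^\flat Y\sigma_{AB}+\tfrac12Q^\sharp(D_AD_BY)^{\mathrm{TF}} .
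\]
The last term is absent for $\ell=1$. We look for $h=H_{ab}Y\,dx^adx^b+r^2KY\sigma$. The $\sharp$ component of $G'h$ is $-\tr H$. After subtracting $G'(-\frac12Q^\sharp Y\hat g)$ from $f$, we may therefore assume $Q^\sharp=0$ and take $H$ trace-free. The condition $\dv f=0$ becomes
\begin{equation}\label{cons}
\nabla^b(r^2Q_{ab})=\tfrac\lambda2Q_a+r\,r_aQ^\flat,\qquad\nabla^a(r^2Q_a)=-r^2Q^\flat .
\end{equation}
The $aA$ and $ab$ components of $G'h=f$ are
\begin{align*}
Q_a={}&\nabla^bH_{ab}-\nabla_aK,\\
Q_{ab}={}&\frac{r^c}{r}\big(2\nabla_{(a}H_{b)c}-\nabla_cH_{ab}\big)+\Big(\frac\lambda{2r^2}+\frac2{r^3}\Big)H_{ab}-\nabla_a\nabla_bK-\frac2rr_{(a}\nabla_{b)}K\\
&+\hat g_{ab}\Big(\hat\Box K+\frac3rr^c\nabla_cK-\frac\mu{2r^2}K-\frac2rr^c\nabla^dH_{cd}-\frac{r^cr^d}{r^2}H_{cd}\Big).
\end{align*}
In two dimensions, every symmetric tensor $T$ satisfies
\begin{equation}\label{codazzi}
\nabla_aT_{bc}-\nabla_bT_{ac}=\hat g_{ac}w_b-\hat g_{bc}w_a,\qquad w=\dv T-d\tr T.
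\end{equation}
Also $2(r_{(a}H_{b)c}r^c)^{\mathrm{TF}}=\eta H_{ab}$. Set
\begin{equation}\label{Zdef}
Z_a=H_{ab}r^b-r\nabla_aK
\end{equation}
and $S_{ab}=Q_{ab}+r^{-1}r_{(a}Q_{b)}$. With these identities, the two equations above give
\begin{equation}\label{even}
\begin{gathered}
S_{ab}^{\mathrm{TF}}=r^{-3}\big(\nabla_{(a}(r^2Z_{b)})\big)^{\mathrm{TF}}+\frac{\Lambda}{2r^2}H_{ab},\qquad
\tr S=-r^{-3}\nabla^a(r^2Z_a)-\frac\mu{r^2}K,\\
\nabla_{[a}Z_{b]}=r_{[a}Q_{b]} .
\end{gathered}
\end{equation}

We now construct $Z,K,H$ from $f$. Let $I_a=2r^2(Q_{ab}-\hat g_{ab}Q^c{}_c)r^b$. By \eqref{cons} and \eqref{codazzi}, $\nabla_{[a}I_{b]}=\lambda r_{[a}Q_{b]}$. For a function $\zeta$, define
\begin{equation}\label{ZK}
Z_a=\nabla_a\zeta+\lambda^{-1}I_a,\qquad K=-\frac{\lambda\zeta+2r\,r^aZ_a}{r\Lambda},
\end{equation}
and define $H$ by the first equation in \eqref{even}. The third equation holds automatically. The second becomes
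\[
\Lambda^2\nabla^a\big(\Lambda^{-2}(\nabla_a\zeta+\lambda^{-1}I_a)\big)-\frac{\mu\lambda}{r^2\Lambda}\zeta=-r\tr S .
\]
For $\Psi=\zeta/\Lambda$ this is \eqref{master}, with potential $\mu\lambda r^{-2}\Lambda^{-1}+\Lambda\hat\Box\Lambda^{-1}=\V_+$. We solve it by Lemma \ref{scalar}.

It remains to check that $G'h=f$. The three equations \eqref{even} determine all components of $\nabla_a(r^2Z_b)$. Contracting with $r^b$, we find
\[
\nabla_a\big(2r\,r^bZ_b+r\Lambda K\big)=(\Lambda-\lambda)Z_a+I_a-\Lambda\big(H_{ab}r^b-r\nabla_aK\big).
\]
By \eqref{ZK}, the left side equals $I_a-\lambda Z_a$. So \eqref{Zdef} holds. Consequently \eqref{even} holds both for $f$ and for $G'h$, with the same $Z,K,H$. The components of the residual thus satisfy
\[
E_a=e\,r_a,\qquad E_{ab}=-r^{-1}e\,r_ar_b
\]
for a function $e$. Substituting these into \eqref{cons} and eliminating $E^\flat$ gives $\Lambda e=0$. Hence $e=0$, and then $E^\flat=0$.

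\subsubsection{The spherical mode}
For the metric $-e^{2\varphi}(1-2\varpi/r)du^2-2e^\varphi du\,dr+r^2\sigma$, one has
\[
G_{rr}=2r^{-1}\p_r\varphi,\qquad G^u{}_u=-2r^{-2}\p_r\varpi .
\]
We linearize these two equations and integrate them from $r=\infty$. The residual has $E_{rr}=E_{ur}=0$. Contracting $\dv E=0$ with $\p_u$ gives $\p_r(r^2E_{uu})=0$, so $E_{uu}=0$ by decay. The first equation in \eqref{cons}, with $\lambda=0$, then gives $E^\flat=0$.

In every case we have used a fixed finite number of tame operations, each of which loses a number of powers of $r$ independent of $J$. This proves the claim at the start of this subsection.

\subsection{Recovering the decay at null infinity}
\begin{proof}[Proof of Proposition \ref{solver}]
Assume $J\ge c_0+5$, and start from the solution $h$ just constructed. We say that a quantity has \emph{order $j$} if it is obtained from $f$ by an operator tame from $J+1$ to $j$. Thus $h$ has order $J-c_0$.

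Let $\mathbf D$ be the connection of $g_0$, let $\bar h$ be the trace reversal of $h$, and let $w=\dv\bar h$. Replacing $h$ by $h-\mathcal L_\xi g_0$ preserves $G'h$ and replaces $w$ by $w-\mathbf D^\alpha\mathbf D_\alpha\xi$. In Cartesian components, $\mathbf D^\alpha\mathbf D_\alpha$ differs from the scalar operator $\Box_{g_0}$ by a first order operator with coefficients $O(r^{-2})$.

Suppose that $w$ has order $j+1$. By \eqref{box}, $\xi_\mu=\Box_{g_0}^{-1}w_\mu$ has order $j$, and the new $w$ has order $j+2$. After $c_0+1$ such steps, $w$ has order $J+1$ and $h$ has order $J-c_0-1$.

Now use the identity
\[
2(G'h)_{\mu\nu}=-\mathbf D^\alpha\mathbf D_\alpha\bar h_{\mu\nu}-2R_\mu{}^\alpha{}_\nu{}^\beta\bar h_{\alpha\beta}+2\mathbf D_{(\mu}w_{\nu)}-(g_0)_{\mu\nu}\dv w .
\]
If $h$ has order $j<J$, it shows that $\Box_{g_0}(\bar h_{\mu\nu})$ has order $j+2$. By the estimate and the uniqueness in \eqref{box}, $h$ then has order $j+1$. After finitely many repetitions $h$ has order $J$, and we set $\mathbf Sf=h$.
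\end{proof}

\section{Global existence for the scattering problem}\label{sec4}
The constants are chosen in the following order. First $L\ge m+3$ is fixed in terms of $m$ alone, in Section \ref{secBoot}. Then we fix $J\ge L+3$ so that Proposition \ref{solver} holds. Let $c\ge4$ be an integer for which both that proposition and \eqref{bondi} hold, and set
\[
c_*=3c,\qquad\theta=N-3c .
\]
The threshold $N_0$ is chosen next, and $u_0$ last.

\subsection{The formal series}
We look for a formal solution $g_0+\sum_{n\ge1}\epsilon^nh_n$, with $h_n=b_n+z_n$. Write
\[
\mathcal E(g_0+b+z)=\mathcal E(g_0+b)+G'z+\mathcal N(b,z).
\]
Here $\mathcal N$ is a polynomial in $b$, $z$ and their first two derivatives, with coefficients polynomial in $r^{-1}$ and $\omega$. Each of its monomials has at least two factors, and at least one factor comes from $z$. In particular, $\mathcal N=O(r^{-J-1})$ when $b=O(r^{-1})$ and $z=O(r^{-J})$.

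Define inductively
\begin{equation}\label{rec}
z_n=\mathbf Sf_n,\qquad f_n=-e_n-[\epsilon^n]\,\mathcal N\Big(\sum_i\epsilon^ib_i,\sum_{i<n}\epsilon^iz_i\Big),
\end{equation}
where $[\epsilon^n]$ denotes the coefficient of $\epsilon^n$. By induction, the metric $g_0+\sum_i\epsilon^ib_i+\sum_{i<n}\epsilon^iz_i$ has Einstein tensor $-\epsilon^nf_n+O(\epsilon^{n+1})$. The contracted Bianchi identity then gives $\dv f_n=0$, as Proposition \ref{solver} requires.

\begin{proposition}\label{series}
There is $\nu=\nu(s,m)$, independent of $N$, with the following property. For $N\ge4c$ and $\Theta\in\G_{s,N}$, there is $A$ such that
\begin{equation}\label{terms}
r|\p^\alpha b_n|+r^J|\p^\alpha z_n|\le(An^\nu u^{-\theta})^n\qquad(n\ge1,\ |\alpha|\le m+5).
\end{equation}
\end{proposition}
\begin{proof}
Fix $n$. For $0\le i\le n$, set $k_i=2(m+5)+2c(n-i)$, and take $\B=k_0^{\,s}$ in \eqref{norm}. For $1\le i\le n$, let
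\[
x_i=\|b_i\|_{1,i\theta+c;k_i}+\|z_i\|_{J,i\theta+c;k_i}.
\]
We estimate $f_i$ in the norm $\|\cdot\|_{J+1,i\theta+2c;k_i+c}$.

Since $iN-c\ge i\theta+2c$, the term $e_i$ is controlled by \eqref{bondi} and \eqref{gev}. The same two estimates control $b_i$. A monomial of $\mathcal N$ has $d\ge2$ factors, whose indices $i_1,\dots,i_d$ are less than $i$ and sum to $i$. Their weights in $u$ add up to at least $i\theta+2c$. Each factor is controlled at level $k_i+2c\ge k_i+c+4$, which allows for two derivatives. By \eqref{alg}, \eqref{der} and the tame estimate for $\mathbf S$,
\[
x_i\le\mathsf D\Big(1+\sum_{d\ge2}\ \sum_{i_1+\dots+i_d=i}x_{i_1}\cdots x_{i_d}\Big),\qquad\mathsf D=C_\Theta\B^{c'}\ge1 .
\]
Here $c'$ depends only on $J$, and $C_\Theta$ only on $J$ and $\|\Theta\|_\G$.

Put $t=(8\mathsf D)^{-2}$ and $X_i=\sum_{l\le i}x_lt^l$, with $X_0=0$. If $X_{i-1}\le(4\mathsf D)^{-1}$, then
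\[
X_i\le\mathsf D\big(2t+2X_{i-1}^2\big)\le(4\mathsf D)^{-1}.
\]
By induction, $x_n\le t^{-n}=(8\mathsf D)^{2n}$. Passing from $x_n$ to pointwise bounds on $m+5$ derivatives costs a factor $C\B^{5(m+5)}$. Since $\B\lesssim n^s$, this proves \eqref{terms} with $\nu=s(2c'+5m+25)$.
\end{proof}

We now choose $N_0$ so large that every $N\ge N_0$ satisfies
\begin{equation}\label{N0}
N\ge4c,\qquad\theta\ge\nu+1,\qquad2\theta-2\ge N+1 .
\end{equation}

\subsection{Summation of the series}
Define
\[
\ga=g_0+b+\sum_{n\ge1}\chi(u-n)z_n .
\]
At time $u$, only the terms with $n\le u$ contribute.

\begin{proposition}\label{approx}
For large $u$ and $|\alpha|\le m+5$,
\begin{equation}\label{appsize}
r|\p^\alpha(\ga-g_0)|+r^J|\p^\alpha(\ga-g_0-b)|\lesssim u^{-\theta},\qquad|\p^\alpha(\ga-g_0-h_1)|\lesssim u^{-2\theta}.
\end{equation}
For $|\alpha|\le m+3$,
\begin{equation}\label{apperr}
|\p^\alpha\Ric(\ga)|\lesssim(2A/u)^{u-1}r^{-J}.
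\end{equation}
\end{proposition}
\begin{proof}
By \eqref{N0}, the right side of \eqref{terms} is at most $(A/u)^n$ when $n\le u$. We use this bound for $n>2\theta$, and the bound $O(u^{-n\theta})$ for the finitely many smaller $n$. This gives \eqref{appsize}.

Let $q\le u\le q+1$, with $q$ a large integer. By \eqref{rec}, the polynomial $\mathcal E(g_0+\sum\epsilon^nb_n+\sum_{n<q}\epsilon^nz_n)$ has no terms of degree less than $q$ in $\epsilon$. Its terms of degree $n\ge q$ all come from $\mathcal N$. There are at most $C2^n$ of them, and all their factors have indices less than $q$. Each term, with its derivatives of order at most $m+3$, is therefore $O((A/u)^nr^{-J-1})$. At $\epsilon=1$ their sum is $O((2A/u)^qr^{-J-1})$.

The remaining piece $\chi(u-q)z_q$ of $\ga$ changes $\mathcal E$ by $O((A/u)^qr^{-J})$. This proves \eqref{apperr}.
\end{proof}

Since $b(\p_r,\p_r)=0$, we have
\[
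|\ga^{uu}|\lesssim|\ga-g_0-b|+|\ga-g_0|^2\lesssim r^{-2}u^{-\theta}.
\]
So for large $u_0$, the metric $\ga$ satisfies \eqref{close} with $\varepsilon_0/2$. Moreover, the bounds $|\p^\alpha\ga|\le C_mr^{-1}$ for $1\le|\alpha|\le m+5$ then hold with a constant that depends only on $m$.

\subsection{Bootstrap argument}\label{secBoot}
We look for $g=\ga+y$ in wave gauge relative to $\ga$. Let
\[
W^\mu=g^{\alpha\beta}\big(\Gamma^\mu_{\alpha\beta}(g)-\Gamma^\mu_{\alpha\beta}(\ga)\big).
\]
For large $T$, consider the problem
\begin{equation}\label{reduced}
\Ric(g)-\tfrac12\mathcal L_Wg=\big(1-\chi(T-\tau)\big)\Ric(\ga),\qquad y=0\ \text{ for }\tau\ge T .
\end{equation}
This is a system of quasilinear wave equations,
\[
g^{\alpha\beta}\p_\alpha\p_\beta y=2\chi(T-\tau)\Ric(\ga)+\mathcal Q .
\]
The term $\mathcal Q$ is a sum of expressions
\[
\p\ga\,\p y,\qquad\p y\,\p y,\qquad\p^2\ga\,y,\qquad\p\ga\,\p\ga\,y,
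\]
with coefficients that are smooth functions of $\ga$ and $y$. We solve it towards the past. By Lemma \ref{energy}, no boundary conditions are needed.

Suppose that a smooth solution exists on $\M_{\tau_1}$ and satisfies
\begin{equation}\label{boot}
|\p^\alpha y|\le\varepsilon_1r^{-2}\qquad(|\alpha|\le m+1),
\end{equation}
where $\varepsilon_1$ is a small absolute constant that ensures \eqref{close}. Let
\[
\mathbb E=\sum_{|\alpha|\le m+4}\|\p^\alpha y\|_L .
\]
Commute the equation with $\p^\alpha$, $|\alpha|\le m+3$. Apart from the principal part and the source, each term is a derivative of $y$ of order at most $m+4$, times a factor bounded by $C_mr^{-1}$. That factor contains either a derivative of $\ga$, or a derivative of $y$ covered by \eqref{boot}. Lemma \ref{energy} gives
\[
L\,\mathbb E\le C_m\mathbb E+C_m\sum_{|\alpha|\le m+3}\|r\,\p^\alpha\Ric(\ga)\|_L .
\]
We fix $L$ large in terms of $m$, so that the first term on the right is absorbed. Since $J\ge L+3$, \eqref{apperr} gives
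\[
\mathbb E^2\lesssim\int_{u_0}^\infty e^{2Lu}\Big(\frac{2A}u\Big)^{2u-2}du\ \int_{3/2}^\infty r^{2L+3-2J}\,dr .
\]
The right side is independent of $T$ and $\tau_1$, and it tends to $0$ as $u_0\to\infty$.

At each of its points, $\M_{\tau_1}$ contains a future-pointing cone of fixed height and opening. The Sobolev inequality on such cones yields
\begin{equation}\label{ybound}
|\p^\alpha y|\le C_Lr^{1/2}e^{-L\tau}\mathbb E=C_Lr^{1/2-L}e^{-Lu}\mathbb E\qquad(|\alpha|\le m+1).
\end{equation}
For large $u_0$, this improves \eqref{boot}. The region $\M\cap\{\tau\le T\}$ is compact. By the standard local existence and continuation theorems for quasilinear wave equations, the solution of \eqref{reduced} exists on all of $\M$.

Let $T\to\infty$ along a subsequence. We obtain $y\in C^m(\M)$, satisfying \eqref{ybound} for $|\alpha|\le m$, with $\mathbb E<\infty$ and
\begin{equation}\label{red2}
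\Ric(g)=\tfrac12\mathcal L_Wg .
\end{equation}

\subsection{The gauge condition and the end of the construction}
By \eqref{red2} and the Bianchi identity, $W$ solves a homogeneous wave equation, which gives
\[
|g^{\alpha\beta}\p_\alpha\p_\beta W|\le Cr^{-1}(|W|+|\p W|).
\]
We know that $\|W\|_L+\|\p W\|_L<\infty$, where the norms are now taken over $\M$. Apply \eqref{crude} to $\chi(T-\tau)W$, with $L-1$ in place of $L$. The terms above are absorbed, since $L$ is large. Because $r\le e^\tau$, the terms containing derivatives of $\chi$ are bounded by the part of $\|W\|_L+\|\p W\|_L$ that comes from $T-1\le\tau\le T$. This tends to $0$ as $T\to\infty$. Hence $W=0$, and $\Ric(g)=0$.

Part (1) of Theorem \ref{thm1} follows from \eqref{appsize} and \eqref{ybound}. They also give $g-g_0-b=O(r^{-m})$, which is the first statement in part (2). The curves on which $\omega$ and $u+r^{-1}$ are constant have tangent $\p_r+r^{-2}\p_u$. Its squared length is $-2r^{-2}-\eta r^{-4}$ for $g_0$, and $g-g_0$ changes this by $O(r^{-2}u^{-\theta})$. These curves are therefore future timelike for large $u_0$, and they reach $r=\infty$ at finite $u$. This proves part (2).

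We record for later use that, on $\frac32\le r\le3$,
\begin{equation}\label{near}
g-g_0=O(u^{-\theta}),\qquad g-g_0-h_1=O(u^{-2\theta})\qquad\text{in }C^m .
\end{equation}

\section{The event horizon}\label{sec5}
\subsection{Continuous extension}
We construct Gaussian null coordinates, as in \cite{MI}, along an ingoing null hypersurface close to $r=2$.

For $g_0$, the graph $r=2+\phi(u,\omega)$ is null exactly when
\[
2\p_u\phi+\eta+r^{-2}|D\phi|^2=0 .
\]
By \eqref{near} and the implicit function theorem, the corresponding condition for $g$, for large $u$ and small $(\phi,D\phi)$, has the form
\[
\p_u\phi+\kappa\phi=F_0(\phi,D\phi)+F_1(u,\omega,\phi,D\phi).
\]
Here $F_0$ vanishes to second order at the origin, and $F_1=O(u^{-\theta})$ in $C^m$. We solve this equation forward from $\phi=0$ at a large time $u_1$. Differentiate in $\omega$ and integrate along characteristics. The norm $\mathcal X(u)=\|\phi(u)\|_{C^{m-1}(S^2)}$ then obeys
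\[
\mathcal X'\le-\kappa\mathcal X+C\mathcal X^2+Cu^{-\theta}
\]
as long as it is small. So the solution is global, and $\phi=O(u^{-\theta})$ in $C^{m-1}$. Derivatives in $u$ are controlled by the equation.

Normalize the null generator $n$ of this hypersurface by $n(u)=1$. Then $n=\p_u+O(u^{-\theta})$, and $\nabla^g_nn=-(\kappa+a)n$ with $a=O(u^{-\theta})$ in $C^{m-3}$. Each generator has a limiting angle $\omega'=\omega+O(u^{1-\theta})$. It also has an affine parameter $U$, defined by
\[
\frac{dU}{du}=\kappa\exp\Big(-\kappa u+\int_u^\infty a\Big),\qquad U\to0\ \text{ as }u\to\infty .
\]
Writing $U=-e^{-\kappa u'}$, we have $u'=u+O(u^{1-\theta})$.

From the point $(u',\omega')$, send out the transversal null geodesic that is orthogonal to the sphere of constant $u'$. Normalize it so that its product with $\p_{u'}$ is $-1$, and call its affine parameter $\rho$. For $g_0$, this procedure gives back the original coordinates, with $r=2+\rho$. By smooth dependence for ordinary differential equations, it defines for $g$ a diffeomorphism
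\begin{equation}\label{Phi}
\Phi=\mathrm{id}+O(u^{1-\theta})\quad\text{in }C^{m-4},\qquad|\rho|\le\tfrac14,\quad u\text{ large}.
\end{equation}
Dropping the primes, we have
\begin{equation}\label{gauss}
\Phi^*g=-2\,du\,d\rho+(-2\kappa\rho+\rho^2\mathsf F)\,du^2+2\rho\,\mathsf f_A\,du\,d\omega^A+\gs_{AB}\,d\omega^Ad\omega^B .
\end{equation}
The coefficient $-2\kappa\rho$ expresses that $\nabla^g_{\p_u}\p_u=-\kappa\p_u$ on $\rho=0$. The functions $\mathsf F,\mathsf f,\gs$ differ from their Schwarzschild values by $O(u^{1-\theta})$ in $C^{m-7}$.

Now put $U=-e^{-\kappa u}$ and $V=\rho e^{\kappa u}$. Then \eqref{gauss} becomes
\[
-\frac2\kappa\,dU\,dV+\frac{V^2}{\kappa^2}\mathsf F\,dU^2+\frac{2V}\kappa\mathsf f_A\,dU\,d\omega^A+\gs_{AB}\,d\omega^Ad\omega^B .
\]
As $U\to0$ with $V$ bounded, $u\to\infty$ and $\rho\to0$. The coefficients thus converge to their Schwarzschild values. So do their derivatives by $\p_A$ and by $\p_V=|U|\p_\rho$. This proves part (3), and completes the proof of Theorem \ref{thm1}.

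\subsection{A gauge invariant part of the shear}
For a symmetric tensor $h$, define a function of $(u,\omega)$ by
\[
\Xi[h]=\operatorname{curl}\dv\big(\p_uh_{AB}-D_Ah_{uB}-D_Bh_{uA}\big)^{\mathrm{TF}}\Big|_{r=2},
\]
where all the operations refer to $\sigma$. For $h=\mathcal L_\xi g_0$, the trace-free tensor here is $-2(D_AD_B\xi_u)^{\mathrm{TF}}$. Its divergence is a gradient, so $\Xi[\mathcal L_\xi g_0]=0$.

Let $\xi=\Phi-\mathrm{id}$. By \eqref{near} and \eqref{Phi},
\[
\Phi^*g-g_0=h_1+\mathcal L_\xi g_0+O(u^{2-2\theta})\quad\text{in }C^3 .
\]
Let $\mathsf s=\p_u\gs|_{\rho=0}$. Since the $uA$ components of \eqref{gauss} vanish at $\rho=0$, we obtain from \eqref{N0} that
\begin{equation}\label{compare}
\operatorname{curl}\dv\mathsf s^{\mathrm{TF}}=\Xi[h_1]+O(u^{-N-1}).
\end{equation}

\begin{lemma}\label{generic}
For $\Theta$ in a dense $G_\delta$ subset of $\G_{s,N}$, there is a dense set of $\omega\in S^2$ at which
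\begin{equation}\label{lower}
\limsup_{u\to\infty}u^{N+1}|\Xi[h_1](u,\omega)|=\infty .
\end{equation}
\end{lemma}
\begin{proof}
The map $\Theta\mapsto h_1$ is linear and commutes with rotations and translations in $u$. The value of $h_1$ at time $u$ depends only on $\Theta$ at times $u'\ge u$.

We first find one datum with $\Xi[h_1]\not\equiv0$. Let $\Theta_0=\psi(u)D_{(A}Y^*_{B)}$, where $Y$ has degree $2$. Here $\psi\ne0$ is supported in $(1,2)$ and has Gevrey order less than $s$. Then $G'h_1=0$, and $h_1=0$ for $u\ge2$. Write the odd component of $h_1$ along $Y$ as
\[
h_{aA}=h_aY^*_A,\qquad h_{AB}=\mathsf hD_{(A}Y^*_{B)} .
\]
A gauge transformation removes $\mathsf h$ and replaces $h_a$ by $\tilde h_a=h_a-\frac12r^2\nabla_a(r^{-2}\mathsf h)$. As $r\to\infty$, we have $\p_u\mathsf h=r\psi'+O(1)$ and $h_u=O(1)$. Therefore
\begin{equation}\label{grow}
\tilde h_u=-\tfrac12r\psi'(u)+O(1).
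\end{equation}
By \eqref{odd}, $4\tilde h_a=\epsilon_{ab}\nabla^b(r\Psi)$, where $\Psi$ solves \eqref{master} with $\V_-$ and $F=0$. The component of $\Xi[h_1]$ along $Y$ is a nonzero multiple of $\tilde h_u|_{r=2}$, and hence of $\p_u\Psi|_{r=2}$.

Suppose that it vanishes for all $u\ge1$. Then $\Psi=0$ on $r=2$. Let $\Psi_*(r)$ be the supremum of $|\Psi|$ over $u\ge1$ and the radial interval $[2,r]$. The curves in \eqref{transport} stay in this interval, and $\Psi$ vanishes for $u\ge2$. So $\Psi_*(r)\le C\int_2^r\Psi_*$. By Gr\"onwall's inequality, $\Psi=0$ for $r\ge2$. This contradicts \eqref{grow}.

Now fix $\omega$. After rotating $\Theta_0$, we may assume that $\Xi[h_1](u_*,\omega)\ne0$ for some $u_*\ge1$. For each $u$, the expression $u^{N+1}\Xi[h_1](u,\omega)$ is a bounded linear functional of $\Theta\in\G_{s,N}$. The translate $\Theta_0(\cdot-T)$ has norm $O(T^N)$, while the functional at $u=u_*+T$ takes on it a value of size $T^{N+1}$. So these functionals are not uniformly bounded.

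By the Banach--Steinhaus theorem, \eqref{lower} holds at $\omega$ for a dense $G_\delta$ set of data. Intersect these sets over a countable dense set of $\omega$.
\end{proof}

\subsection{Blow-up at the horizon}
\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\Theta$ as in Lemma \ref{generic}. We claim that there is no nonempty open set $O\subset S^2$ for which
\begin{equation}\label{expdecay}
\|\mathsf s\|_{L^2([u,u+1]\times O)}\lesssim e^{-\delta u}\qquad\text{with some }\delta>0 .
\end{equation}
Indeed, $\mathsf s$ is bounded in $C^4$, since $m\ge12$. By interpolation, \eqref{expdecay} would make its $C^2$ norm decay exponentially on a smaller open set. This is incompatible with \eqref{compare} and \eqref{lower}.

\emph{The Christoffel symbols.} At fixed $V$, we have $\p_U=(\kappa|U|)^{-1}(\p_u-\kappa\rho\p_\rho)$ and $\rho=|U|V$. So, for bounded $V$,
\[
\p_U\gs=(\kappa|U|)^{-1}\,\mathsf s+O(1).
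\]
Suppose that the Christoffel symbols were square integrable near a point of $\hori$. Then so would be $\p_U\gs$. Since $dU=\kappa|U|\,du$, we would have
\[
\int^\infty e^{\kappa u}\|\mathsf s(u)\|_{L^2(O)}^2\,du<\infty
\]
for some open set $O$. This implies \eqref{expdecay}, a contradiction.

\emph{The curvature.} On $V=0$, the parameter $U$ is affine. The Jacobi equation along the generators gives
\[
R_{UAUB}=-\frac1{2\kappa^2U^2}\Big(\p_u\mathsf s+\kappa\,\mathsf s-\tfrac12\,\mathsf s\,\gs^{-1}\mathsf s\Big)_{AB}.
\]
For bounded $V$, the same formula holds up to $O(|U|^{-1})$, because the curvature of \eqref{gauss} is bounded in $C^1$ in the coordinates $(u,\rho,\omega)$.

Suppose that $R_{UAUB}$ were bounded near a point of $\hori$, or on an open set of generators of $\{V=0\}$. Then, on some open set $O$,
\[
|\p_u\mathsf s+\kappa\,\mathsf s|\lesssim|\mathsf s|^2+e^{-\kappa u}.
\]
Since $\mathsf s\to0$, this gives $|\mathsf s|\lesssim e^{-\kappa u/2}$ on $O$. Again we obtain \eqref{expdecay}, a contradiction.

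On $\{V=0\}$, the tensor $R_{UAUB}$ is the tidal curvature of the generators, and $\gs$ converges to $4\sigma$. Both parts of the theorem follow.
\end{proof}

\end{document}
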